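# Closed 4-manifolds that need arbitrarily many stabilizations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is no bound on the number of copies of $S^2\times S^2$ needed to make two stably diffeomorphic closed 4-manifolds diffeomorphic. The manifolds can be chosen orientable and simple homotopy equivalent, or nonorientable and homeomorphic. In particular, for every $n\ge1$ there is a closed exotic pair that needs exactly $n$ stabilizations. We deduce lower bounds for paths in Islambouli's complex of trisections. The obstruction is a stably trivial vector bundle over a family of characters of the fundamental group.

## 1. Introduction

Four-manifolds are closed, connected and smooth unless stated otherwise. Write $S=S^2\times S^2$ and
$$d(M,M')=\min\{k : M\#kS\text{ is diffeomorphic to }M'\#kS\}\in\mathbb N\cup\{\infty\}.$$
We call $M$ and $M'$ *stably diffeomorphic* if $d(M,M')<\infty$.

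Islambouli [I] uses trisections and the pants complex to measure how far apart two 4-manifolds are. His lower bound comes from the signature, and his connectivity theorem rests on Wall's stabilization theorem. This leaves a basic question: can two 4-manifolds that agree on every stable invariant be far apart?

**Previous results.** Homeomorphic orientable 4-manifolds are stably diffeomorphic, by Wall [W] and Gompf [G]. Kreck [K2] reduced stable diffeomorphism to bordism. Homeomorphic nonorientable manifolds can have $d=\infty$ [K1].

In the oriented topological category, one stabilization suffices for finite fundamental groups (Hambleton–Kreck [HK1]). For polycyclic-by-finite groups there is a bound depending on the group (Crowley–Sixt [CS]).

Many stably diffeomorphic pairs have $d\ge1$. These include all orientable exotic pairs and the homotopy inequivalent pairs of Kreck–Schafer [KS]; see [HN] for infinite families. One stabilization can be insufficient for manifolds with boundary (Kang [Ka]) and for diffeomorphisms (Lin [Li]).

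As far as I know, no closed pair with $1<d<\infty$ was known, for any fundamental group. Nicholson [N] records as open, for every $k\ge1$ and in both categories, whether cancellation can fail after $k$ stabilizations. He attributes the smooth question to Kreck and Crowley, and gives a conditional approach through stably free modules. See also [KNV, §6.2].

**New results.**

**Theorem 1.** *For every $k$ there are stably diffeomorphic spin 4-manifolds $M_0,M_1$ such that $M_0\#N_0$ and $M_1\#N_1$ are not homotopy equivalent for any simply connected $N_0,N_1$ with $b_2(N_i)\le k$.*

Thus cancellation fails at every level, both smoothly and topologically, and the cancellation bounds $\operatorname{cb}(\pi)$ of [KNV] are unbounded. The failure persists for exotic pairs.

**Theorem 2.** *For every $n\ge1$ there are homeomorphic nonorientable 4-manifolds $M,M'$ with $d(M,M')=n$.*

**Theorem 3.** *For every $k$ there are orientable 4-manifolds $M,M'$ that are simple homotopy equivalent and stably diffeomorphic, but for which $M\#kS$ and $M'\#kS$ are not homeomorphic.*

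Following [I, §5], call two oriented 4-manifolds *adjacent* if they have possibly unbalanced trisection diagrams $(\Sigma;\alpha,\beta,\gamma)$ and $(\Sigma;\alpha,\beta,\gamma')$, where $\gamma'$ is obtained by replacing one curve of $\gamma$ with a curve meeting it once. Call the adjacency *$\pi_1$-preserving* if the two diagrams normally generate the same subgroup of $\pi_1\Sigma$.

**Corollary 4.** *For every $\ell$ there are stably diffeomorphic 4-manifolds that are joined by a chain of $\pi_1$-preserving adjacencies, but by no such chain of length at most $\ell$.*

Our fundamental groups are infinite and depend on the number of stabilizations. We do not settle whether one stabilization suffices for homeomorphic *orientable* manifolds, in particular for simply connected ones.

**Method and credit.** We encode a stably trivial vector bundle in a group presentation, and recover it from the equivariant intersection form of an associated 4-manifold. For Theorems 2 and 3, bordism invariants force every stable diffeomorphism to exchange two parts of the fundamental group. The bundle forbids that exchange until there are many stabilizations.

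Detecting non-cancellation by vector bundles and Steenrod operations goes back to Swan [Sw] and Raynaud [R]. Evans [E] found generating tuples that need many stabilizations to become Nielsen equivalent. Lustig [Lu] built distinct 2-complexes from commutators with different generating sets. The bordism phenomena in §§6–7 are adapted from Kreck [K1] and Teichner [T].

## 2. A vector bundle built from $\pi_2$

Let $X$ be a connected finite complex. A *character* is a homomorphism $\rho:\pi_1X\to U(1)$, and $H_*(X;\rho)$ is homology with the corresponding twisted complex coefficients. A *family* is a continuous map from a sphere to the space of characters.

Each $x\in\pi_2X=H_2(\widetilde X)$ gives a class $x_\rho\in H_2(X;\rho)$. Let $K_\rho(X)$ be the span of these classes. Attaching cells to make $X$ aspherical gives Hopf's exact sequence
$$0\to K_\rho(X)\to H_2(X;\rho)\to H_2(\pi_1X;\rho)\to0.\tag{1}$$

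If $X$ is a 2-complex, then $K_\rho(X)$ lies in the vector space with basis the 2-cells, and each $x_\rho$ depends continuously on $\rho$. Over a family on which its dimension is constant, it therefore forms a subbundle $K(X)$ of a trivial bundle. The subspace $K_{\bar\rho}(X)$ is the complex conjugate of $K_\rho(X)$.

Now let $M$ be a 4-manifold with orientation character $w$, and put $\rho^*=\bar\rho w$. Poincaré duality gives a nonsingular bilinear intersection pairing
$$H_2(M;\rho)\times H_2(M;\rho^*)\to\mathbb C.$$
Define
$$\mathcal H_\rho(M)=K_\rho(M)\big/\big(K_\rho(M)\cap K_{\rho^*}(M)^\perp\big).$$

For $x,y\in\pi_2M$, the number $x_\rho\cdot y_{\rho^*}$ is a fixed finite sum of terms $\pm\rho(g)$, so it is continuous in $\rho$. Suppose $\mathcal H_\rho(M)$ has constant dimension $r$ over a family. Near any parameter, choose $x_1,\dots,x_r$ and $y_1,\dots,y_r$ with nonsingular pairing matrix. The $x_i$ then give a local frame, and transitions between such frames are continuous by Cramer's rule.

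We obtain a vector bundle $\mathcal H(M;\rho)$ in which every $x_\rho$ is a continuous section. A homotopy equivalence $f:M\to M'$ preserves $\pi_2$ and, up to sign, the pairing. Hence
$$\mathcal H(M;\rho\circ f_*)\cong\mathcal H(M';\rho).\tag{2}$$

## 3. Encoding a bundle in a presentation

Fix an odd prime $p$.

**Lemma 3.1.** *There is a stably trivial complex vector bundle $E$ of rank 2 over $S^{2p+1}$ such that $E\oplus E\oplus\mathbb C^j$ is nontrivial whenever $4+j\le p$.*

*Proof.* Let $\alpha_1\in\pi_{2p}(S^3)=\pi_{2p}(SU(2))$ be the classical element detected by the Steenrod power $\mathcal P^1$ [To, Ch. XIII]. Let $E$ have clutching map $\alpha_1$. It is stably trivial because $\pi_{2p}(U)=0$.

The clutching class of $E\oplus E\oplus\mathbb C^j$ is the image of $2\alpha_1$. If this bundle were trivial with $4+j\le p$, the inclusion $S^3\to SU(p)$ would extend to a map
$$g:C=S^3\cup_{2\alpha_1}e^{2p+1}\to SU(p).$$
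The ring $H^*(SU(p);\mathbb F_p)$ is exterior on classes $x_3,x_5,\dots,x_{2p-1}$. So $\mathcal P^1x_3$, which has degree $2p+1$, is decomposable, and its pullback to $C$ vanishes. But $g^*x_3$ generates $H^3(C;\mathbb F_p)$, and $\mathcal P^1$ is nonzero on this group because $p$ is odd. ∎

Choose $n\ge1$ with $E\oplus\mathbb C^n$ trivial, and put $m=n+2$. There is then a continuous $m\times n$ matrix $B(z)$, for $z\in S^{2p+1}$, such that
$$B(z)^*B(z)=I_n,\qquad E_z\cong\{c\in\mathbb C^m: cB(z)=0\}.$$

**The group.** We define an $m\times n$ matrix $\mathbf B$ and an $n\times m$ matrix $\mathbf C$ over the group ring of a free group $F$. The basis $\mathbf t$ of $F$ consists of a letter $\tau$ and two letters $u_e,v_e$ for each of the $2mn$ matrix positions $e$. The entry in position $e$ is
$$u_e+u_e^{-1}+\tau(v_e+v_e^{-1}).$$

Setting $\tau=i$, $u_e=\exp(i\arccos(\operatorname{Re}\zeta/2))$ and $v_e=\exp(i\arccos(\operatorname{Im}\zeta/2))$ gives this entry any prescribed value $\zeta$ in the unit disc. So there is a family $\rho_z$ of characters of $F$ with
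$$\rho_z(\mathbf B)=B(z),\qquad\rho_z(\mathbf C)=B(z)^*.$$

Adjoin free generators $a_1,\dots,a_n$. For a word $y$ and $f=\sum_k n_kg_k\in\mathbb ZF$, write $y^f=\prod_k g_ky^{n_k}g_k^{-1}$, in any fixed order. Put
$$b_j=\prod_i a_i^{\mathbf B_{ji}},\qquad J=\Big\langle \mathbf t,a_1,\dots,a_n\ \Big|\ a_i^{-1}\prod_j b_j^{\mathbf C_{ij}}\quad(1\le i\le n)\Big\rangle.$$
Let $X_J$ be the presentation complex.

Killing the $a_i$ gives a retraction $J\to F$. After applying it, the Fox derivatives of the relators with respect to $\mathbf t$ vanish. Those with respect to the $a_i$ form the matrix
$$\mathbf C\mathbf B-I_n.\tag{3}$$
The entries of $\mathbf B$ have even augmentation, so $J\to F$ induces an isomorphism on $H_1(-;\mathbb Z/2)$.

**Two presentations.** The relations show that both tuples
$$\mathbf y_0=(\mathbf t,a_1,\dots,a_n,1,1),\qquad \mathbf y_1=(\mathbf t,b_1,\dots,b_m)$$
generate $J$. They have the same length. Form $X_i$ from $X_J$ by adding a generator $s$ and one relator $[s,y]$ for each entry $y$ of $\mathbf y_i$.

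The complexes $X_0$ and $X_1$ have the same numbers of cells and the same fundamental group
$$G=J\times\langle s\rangle.$$
Regard $\rho_z$ as a family of characters of $G$ through $G\to J\to F$.

**Lemma 3.2.**

1. *For every character $\rho$ of $G$, the space $K_\rho(X_0)$ contains the coordinate plane $\mathbb C^2$ spanned by the two relators $[s,1]$.*
2. *If $\rho(s)=1$, then $\dim K_\rho(X_1)=\dim K_\rho(X_0)$.*
3. *Over the family $\rho_z$, we have $K(X_0)=\mathbb C^2$ and $K(X_1)\cong E$.*

*Proof.* The two cells in (1) are attached along freely trivial words, so they are spherical.

Let $Y_i$ be a rose with one petal for each entry of $\mathbf y_i$, mapped to $X_J$ by that tuple. Then $X_i=X_J\cup_{Y_i}(Y_i\times S^1)$. If $\rho(s)=1$, the cellular chain complex and the Künneth formula give compatible splittings
$$H_2(X_i;\rho)=H_2(X_J;\rho)\oplus H_1(Y_i;\rho),\qquad H_2(G;\rho)=H_2(J;\rho)\oplus H_1(J;\rho).$$
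By Hopf's sequence,
$$K_\rho(X_i)=K_\rho(X_J)\oplus\ker\big(H_1(Y_i;\rho)\to H_1(J;\rho)\big).\tag{4}$$
The last map is onto because $\mathbf y_i$ generates $J$. Its source has dimension $|\mathbf y_i|-1+\dim H_0(J;\rho)$, which is independent of $i$. This proves (2).

For (3), we first show that $K_{\rho_z}(X_J)=0$. An element of $\pi_2X_J$ is a cellular 2-cycle over $\mathbb ZJ$. Its image over the domain $\mathbb C[F^{\rm ab}]$ is a row vector annihilated by $\mathbf C\mathbf B-I_n$. This matrix has nonzero determinant, since it specializes to $-I_n$ when all $u_e=v_e=i$. So the row vector is zero. As $\rho_z$ factors through $F^{\rm ab}$, the claim follows.

At $\rho_z$, the matrix $\mathbf C\mathbf B-I_n$ vanishes. Therefore
$$H_1(J;\rho_z)=H_1(F;\rho_z)\oplus\mathbb C^n,\qquad H_1(Y_i;\rho_z)=H_1(F;\rho_z)\oplus\mathbb C^m.$$
The map in (4) is the identity on the first summand. On the second it is the coordinate projection for $i=0$, and $c\mapsto cB(z)$ for $i=1$. ∎

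## 4. From presentations to 4-manifolds

We use the following data:

- a 4-manifold $P$ whose fundamental group $\Pi$ is finite or infinite dihedral, so that $H_2(\Pi;\rho)=0$ for every character $\rho$;
- a finite presentation complex $X$ with fundamental group $\Gamma$;
- $\varepsilon\ge0$ pairs $(s_i,x_i)$, where $s_i$ is a generator of $X$ and $x_i\in\Pi$ is orientation-preserving and of finite order.

Attach 5-dimensional handles to $P\times[0,1]$ as follows. Use an orientable 1-handle for each generator of $X$, a 2-handle for each relator of $X$, and a 2-handle along each $[s_i,x_i]$. Any framings are allowed.

Call the resulting cobordism $W$, and its new end $M$. Since $W$ is obtained from $M$ by attaching 3- and 4-handles,
$$\pi:=\pi_1M=\pi_1W=(\Gamma*\Pi)/\langle\!\langle[s_i,x_i]\rangle\!\rangle.$$
Call a character of $\pi$ *admissible* if it is trivial on $\Pi$ and on the $\varepsilon$ elements $s_i$.

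**Proposition 4.1.** *For admissible $\rho$,*
$$\dim\mathcal H_\rho(M)=2\dim K_\rho(X)+2\varepsilon+b_2(P).$$
*Over an admissible family on which this number is constant,*
$$\mathcal H(M;\rho)\cong K(X)\oplus K(X)\oplus\mathbb C^{2\varepsilon+b_2(P)}.$$

*Proof.* Up to homotopy, $W$ is $P\vee X$ with $\varepsilon$ extra 2-cells. These cells have zero boundary with coefficients in $\rho$ or $\rho^*$. Thus
$$H_2(W;\rho)=H_2(P;\mathbb C)\oplus H_2(X;\rho)\oplus\mathbb C^\varepsilon,$$
and similarly for $\rho^*$.

The first summand dies in the homology of $\pi$, by the hypothesis on $\Pi$. So does the last, because its generators map through $H_2(\mathbb Z\times\langle x_i\rangle;\mathbb C)=0$.

The map $H_2(\Gamma)\to H_2(\pi)$ is injective with either coefficients. Indeed, both characters factor through the homomorphism $\pi\to\Gamma*\{\pm1\}$ given by $w$ on $\Pi$, and $H_2(\Gamma)\to H_2(\Gamma*\{\pm1\})$ is injective by Mayer–Vietoris. Hopf's sequence now gives
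$$K_\rho(W)=H_2(P;\mathbb C)\oplus K_\rho(X)\oplus\mathbb C^\varepsilon,\qquad K_{\rho^*}(W)=H_2(P;w)\oplus K_{\bar\rho}(X)\oplus\mathbb C^\varepsilon.$$

Let $j:M\to W$ be the inclusion. It is onto on $\pi_2$, and hence on the spaces $K$. The kernel $I_\rho$ of $j_*$ on $H_2(M;\rho)$ is spanned by the belt spheres of the 2-handles. With suitable basing, the intersection of a belt sphere with $y\in H_2(M;\rho^*)$ is the coefficient of the corresponding 2-cell in $j_*y$.

Suppose $u\in K_{\rho^*}(M)^\perp$. By Hopf's sequence, the functional $y\mapsto u\cdot y$ factors through $H_2(\pi;\rho^*)$. It therefore factors through
$$H_2(W;\rho^*)/H_2(P;w)\subset C_2(W,P;\rho^*),$$
and so is a linear combination of the coefficient functionals. Nonsingularity of the pairing gives $u\in I_\rho$.

Hence $j_*$ induces a surjection $\mathcal H_\rho(M)\to K_\rho(W)$, whose kernel is the image of $I_\rho$. The pairing identifies this kernel with the functionals on $K_{\rho^*}(M)$ that factor through its quotient $K_{\bar\rho}(X)\oplus\mathbb C^\varepsilon$. We obtain an exact sequence
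$$0\to\big(K_{\bar\rho}(X)\oplus\mathbb C^\varepsilon\big)^*\to\mathcal H_\rho(M)\to K_\rho(W)\to0.$$
This proves the dimension formula.

If the dimension is constant, this is an exact sequence of bundles, because each map takes a spanning set of continuous sections to continuous sections. It splits. Finally, a Hermitian metric identifies the dual of the conjugate of $K(X)$ with $K(X)$. ∎

We use the following form of Kreck's stable diffeomorphism theorem. It is the case of the normal 1-type $B\mathrm{Spin}\times B\pi$ twisted by $\eta$.

**Kreck's theorem** [K2, Theorem 2 and Corollary 3]. *Let $V$ be a compact smooth cobordism between 4-manifolds $M,M'$ of equal Euler characteristic. Suppose $c:V\to B\pi$ induces isomorphisms $\pi_1M\cong\pi\cong\pi_1M'$. If $TV\oplus c^*\eta$ is spin for some real vector bundle $\eta$ over $B\pi$, then $M$ and $M'$ are stably diffeomorphic.*

**Proof of Theorem 1.** Choose $p\ge k+4$. Apply the construction with $P=S^4$, $X=X_i$ and $\varepsilon=0$, using framings that make the cobordism $W_i$ spin. Call its new end $M_i$. The two manifolds have equal Euler characteristic. Kreck's theorem, applied to $W_0\cup_{S^4}W_1\to BG$, shows that they are stably diffeomorphic.

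Suppose $f:M_0\#N_0\to M_1\#N_1$ is a homotopy equivalence. Euler characteristics give $b_2(N_0)=b_2(N_1)=:b\le k$. The manifold $M_i\#N_i$ results from the same construction with $P=N_i$. By Proposition 4.1 and Lemmas 3.1 and 3.2,
$$\mathcal H(M_1\#N_1;\rho_z)\cong E\oplus E\oplus\mathbb C^b$$
is nontrivial.

Put $\rho'_z=\rho_z\circ f_*$. Homotopy invariance and the dimension formula give $\dim K_{\rho'_z}(X_0)=2$ for every $z$. By Lemma 3.2(1), this space is then the fixed coordinate plane. So $\mathcal H(M_0\#N_0;\rho'_z)$ is trivial, contradicting homotopy invariance. ∎

## 5. An exchange that needs many stabilizations

Assume now that $\Pi$ is generated by elements of finite order. Let $x_0,x_1\in\Pi$ be orientation-preserving involutions that are nonzero in $H_1(\Pi;\mathbb Z/2)$. Write $G_i=J_i\times\langle s_i\rangle$ for the copy $\pi_1X_i$ of $G$.

The *two-sided construction* is the construction of §4 with $X=X_0\vee X_1$ and the two pairs $(s_0,x_0)$ and $(s_1,x_1)$. Its fundamental group is
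$$\pi=\widehat G_0*_{\langle x_0\rangle}\Pi*_{\langle x_1\rangle}\widehat G_1,\qquad\widehat G_i=(J_i*\langle x_i\rangle)\times\langle s_i\rangle.$$
It retracts onto $\Pi$. Any automorphism of $\Pi$ exchanging $x_0$ and $x_1$ extends to an automorphism of $\pi$ exchanging $G_0$ and $G_1$.

**Lemma 5.1.** *Every automorphism $\varphi$ of $\pi$ either preserves or exchanges the conjugacy classes of $\widehat G_0$ and $\widehat G_1$, which we call the two sides. It sends each $s_i$ to a conjugate of some $s_j^{\pm1}$. If it preserves the sides, then $\varphi(x_0)$ is conjugate to $x_0$.*

*Proof.* The Bass–Serre tree of the splitting has finite edge stabilizers, so the centralizer of a hyperbolic element is virtually cyclic. The group $\widehat G_i$ surjects onto $F$, so it is not virtually cyclic. Hence $\varphi(s_i)$ is elliptic.

Having infinite order, $\varphi(s_i)$ fixes exactly one vertex. This vertex is then fixed by $\varphi(\widehat G_i)$. Its stabilizer cannot be a conjugate of $\Pi$, so it is a conjugate of some $\widehat G_j$. Apply the same argument to $\varphi^{-1}$. Since an infinite subgroup fixes at most one vertex, $\varphi(\widehat G_i)$ equals that stabilizer.

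This proves the first statement. The second follows because the centre of $\widehat G_i$ is $\langle s_i\rangle$.

If the sides are preserved, then $\varphi(x_0)$ is conjugate either to $x_0$ or to a torsion element of $J_0$. A torsion element of $J_0$ dies in $F$, and hence in $H_1(J_0;\mathbb Z/2)$. But $x_0$ is nonzero in $H_1(\pi;\mathbb Z/2)$. ∎

**Proposition 5.2.** *Let $M,M'$ result from the two-sided construction on $P,P'$, with the same $(\Pi,x_0,x_1)$ and any framings. If $b_2(P)=b_2(P')\le p-12$, then every homotopy equivalence $f:M\to M'$ preserves the sides.*

*Proof.* Put $b=b_2(P)$ and fix $z_0\in S^{2p+1}$. Define an admissible family $\psi_z$ to be $\rho_z$ on $G_1$, $\rho_{z_0}$ on $G_0$, and trivial on $\Pi$. Hopf's sequence and Mayer–Vietoris give $K_\rho(X_0\vee X_1)=K_\rho(X_0)\oplus K_\rho(X_1)$. So
$$\mathcal H(M';\psi_z)\cong E\oplus E\oplus\mathbb C^{b+8},$$
which is nontrivial.

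Put $\psi'_z=\psi_z\circ f_*$. Since $\psi_z$ factors through $F*F$, it kills all torsion. Hence $\psi'_z$ is trivial on $\Pi$. By Lemma 5.1 it is also trivial on $s_0$ and $s_1$, so it is admissible. Comparing ranks gives
$$\dim K_{\psi'_z}(X_0)+\dim K_{\psi'_z}(X_1)=4.$$
Each term is at least 2 by Lemma 3.2(1) and (2). So both equal 2, and $K_{\psi'_z}(X_0)$ is the fixed coordinate plane.

If $f$ exchanges the sides, then $\psi'_z|G_1$ is independent of $z$, and so is $K_{\psi'_z}(X_1)$. Proposition 4.1 then makes $\mathcal H(M;\psi'_z)$ trivial, a contradiction. ∎

## 6. Exotic pairs: proof of Theorem 2

We use two known facts.

- The group $\Omega_4^{\mathrm{Pin}^+}$ is $\mathbb Z/16$. The two $\mathrm{Pin}^+$ structures on $\mathbb{RP}^4$ represent $\pm1$, and the K3 surface represents $8$ [KT, §5]. A $\mathrm{Pin}^+$ structure on a manifold $V$ is equivalent to a spin structure on $TV\oplus3\det TV$.
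- If $M$ is nonorientable, then $M\#K3$ is homeomorphic to $M\#11S$ [K1].

**The manifold $P$.** Let
$$\Pi=\langle\omega\rangle\times D_0\times D_1,\qquad\omega^2=1,\quad D_i\cong(\mathbb Z/2)^2.$$
Let $w:\Pi\to\{\pm1\}$ have kernel $D_0\times D_1$. Let $\theta$ be an involution of $\Pi$ fixing $\omega$ and exchanging $D_0$ and $D_1$. Choose $x_0\in D_0\setminus\{1\}$ and put $x_1=\theta(x_0)$.

We work in $\Omega=\Omega_4^{\mathrm{Pin}^+}(B(D_0\times D_1))$. Using the orientation character as first coordinate, we regard its cycles and bordisms as mapping to $B\Pi$.

For $g\in\Pi$ with $w(g)=-1$, let $R_g\in\Omega$ be the class of $\mathbb{RP}^4$ with invariant $+1$, its generator being sent to $g$. Set
$$\kappa=4R_\omega+\sum_{a\in D_0\setminus\{1\}}R_{\omega a}-\sum_{a\in D_1\setminus\{1\}}R_{\omega a}.$$
The map from $R_\omega$ to $B(D_0\times D_1)$ is constant. Therefore
$$\kappa+\theta_*\kappa=8R_\omega=[K3].\tag{5}$$

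Using connected sums and surgeries on circles, represent $\kappa$ by a connected manifold $P$ for which $\pi_1P\to\Pi$ is an isomorphism. This choice is independent of $p$.

Let $\xi:\Pi\to\{\pm1\}$ be a homomorphism. Put $\delta_i=1$ if $\xi|D_i$ is trivial, and $\delta_i=0$ otherwise. Changing the $\mathrm{Pin}^+$ structure of $R_g$ by $\xi$ gives the invariant $\xi(g)$. Also $\sum_{a\in D_i\setminus\{1\}}\xi(a)=4\delta_i-1$. So changing the structure of $P$ by $\xi$ gives the invariant
$$\mu(\xi)=4\,\xi(\omega)\,(1+\delta_0-\delta_1)\in\mathbb Z/16.\tag{6}$$

**The pair.** Given $k$, choose $p\ge b_2(P)+2k+34$. Apply the two-sided construction to $P$, with framings for which the $\mathrm{Pin}^+$ structure extends over $W$. Call the result $M$, and put
$$M_+=M\#11S,\qquad M_-=M\#K3.$$
These manifolds are homeomorphic.

*They are stably diffeomorphic.* By (5), $\theta_*\kappa+\kappa+[K3]=0$. Hence $P\#11S$, with its map to $B\Pi$ composed with $\theta$, and $P\#K3$ together bound a $\mathrm{Pin}^+$ manifold over $B\Pi$. Glue on the cobordisms to $M_+$ and $M_-$, composing the map on the first with the extension of $\theta$ to $\pi$. The result is a $\mathrm{Pin}^+$ cobordism over $B\pi$ with orientation character $w$. Kreck's theorem applies, with $\eta$ equal to three copies of the line bundle of $w$.

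*They satisfy $d(M_+,M_-)>k$.* Suppose $f:M_+\#kS\to M_-\#kS$ is a diffeomorphism. These manifolds result from the two-sided construction on $P\#(11+k)S$ and $P\#K3\#kS$. By Proposition 5.2 and Lemma 5.1, $f_*(x_0)$ is conjugate to $x_0$.

The $\mathrm{Pin}^+$ structures on either manifold are indexed by homomorphisms $\xi:\pi\to\{\pm1\}$, and all of them extend over the cobordism. Their invariants are therefore $\mu(\xi|\Pi)$ on $M_+\#kS$ and $\mu(\xi|\Pi)+8$ on $M_-\#kS$. By (6):

- On $M_+\#kS$, the invariant is $8$ exactly when $(\delta_0,\delta_1)=(1,0)$. Any two such structures differ by a homomorphism that is trivial on $x_0$.
- On $M_-\#kS$, the invariant is $8$ exactly when $(\delta_0,\delta_1)=(0,1)$. Nontrivial characters of $D_0$ take both values on $x_0$. So two such structures differ by a homomorphism that is nontrivial on $x_0$.

Pulling back the latter two structures by $f$ contradicts the first statement.

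Thus $k<d(M_+,M_-)<\infty$. Stabilizing both manifolds keeps them homeomorphic and lowers a positive value of $d$ by exactly one. Taking $k\ge n$ and stabilizing suitably gives $d=n$. ∎

## 7. Orientable pairs: proof of Theorem 3

**Lemma 7.1.** *Let $h:U\to U'$ be a degree-one homotopy equivalence of oriented 4-manifolds with $\operatorname{Wh}(\pi_1U)=0$. Let $L'\subset U'$ be a framed link of circles. Then $U$ contains a framed link $L$ in the corresponding free homotopy classes such that $h$ induces a simple homotopy equivalence between the surgered manifolds.*

*Proof.* Make $h$ transverse to $L'$. Suppose two components of the preimage lie over the same circle $C'$. Since $h$ is onto on $\pi_1$, they can be joined by an arc whose image is homotopic, relative to its endpoints, into $C'$.

The links have codimension three. So a homotopy that does not change the preimage makes $h$ send a 4-ball around this arc into a tubular neighbourhood $C'\times D^3$. The ball meets the preimage in two trivial arcs. Change the $D^3$ coordinate of $h$ inside the ball so that its zero set is their oriented band sum. This is possible because maps from a four-times punctured 3-sphere to $S^2$ are classified by their local degrees.

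After repeating this, each component of $L'$ has connected preimage, mapping to it with degree one. A further homotopy makes $h$ a bundle isomorphism on tubular neighbourhoods, carrying exterior to exterior. Give $L=h^{-1}(L')$ the pulled-back framing.

The exteriors have the same fundamental groups as $U$ and $U'$. By Mayer–Vietoris in the universal covers and Whitehead's theorem, the map of exteriors is a homotopy equivalence. It is simple because the Whitehead group vanishes. Extend it by the identity over the copies of $D^2\times S^2$ and apply the sum formula for torsion. ∎

**The pair.** Let $Q$ be the $S^2$-bundle over $\mathbb{RP}^2$ whose total space is orientable and not spin. Let $\mathrm{En}$ be an Enriques surface. Both are nonspin, with fundamental group $\mathbb Z/2$ and spin universal cover. Their signatures are $0$ and $-8$.

There is a topological manifold $*Q\simeq Q$ with nonzero Kirby–Siebenmann invariant $\operatorname{ks}$; see [T] and [KPR, §5]. Let $N$ be the simply connected topological manifold with the intersection form of $\mathrm{En}$. It also has $\operatorname{ks}\ne0$.

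Oriented topological 4-manifolds with fundamental group $\mathbb Z/2$ are classified by their intersection form, $w_2$-type and $\operatorname{ks}$ [HK2, Theorem C]. So $\mathrm{En}$ is homeomorphic to $*Q\#N$, and hence homotopy equivalent to $Q\#N$.

Let $\Pi=\langle x_0\rangle*\langle x_1\rangle$ be the infinite dihedral group. Put
$$P=\mathrm{En}\#Q,\qquad P'=Q\#\mathrm{En},$$
with $x_0$ in the first summand in each case. Thus $P'$ is $P$ with its fundamental group relabelled by the exchange $\theta:x_0\leftrightarrow x_1$. Moving the summand $N$ also gives a degree-one homotopy equivalence $P\to P'$ inducing the *identity* on $\Pi$.

Let $\lambda_i$ be the real line bundle over $B\Pi$ that is nontrivial on $x_i$ and trivial on $x_{1-i}$. Put $\eta=2\lambda_0\oplus2\lambda_1$. Then $\eta$ is $\theta$-invariant, and $w_2(\eta)$ pulls back to $w_2(P)$ and $w_2(P')$. We also write $\eta$ for its pullbacks.

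Choose $p\ge2k+22$. Perform the two-sided construction on $P'$, with framings that make $TW'\oplus\eta$ spin, and call the result $M'$.

The homotopy equivalence $P\to P'$ extends over the connected sums with $S^1\times S^3$ produced by the 1-handles. At this level the fundamental group is a free product of copies of $\mathbb Z$ and $\mathbb Z/2$, so its Whitehead group vanishes. Lemma 7.1 gives a two-sided construction $(W,M)$ on $P$ and a simple homotopy equivalence $M\to M'$ inducing the identity on $\pi$.

**They are stably diffeomorphic.** Homotopy invariance gives $w_2(M)=w_2(\eta)$. The map $H^2(W;\mathbb Z/2)\to H^2(M;\mathbb Z/2)$ is injective, so $TW\oplus\eta$ is spin. Since $\pi$ retracts onto $\Pi$, every spin structure on $TP\oplus\eta$ extends over $W$. So the structures on $W$ and $W'$ can be matched along $P=P'$. Apply Kreck's theorem to $W\cup_PW'$, composing the map $W'\to B\pi$ with $\theta$.

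**They are not homeomorphic after $k$ stabilizations.** Here $\pi=\widehat G_0*\widehat G_1$. Homotopic links in a 4-manifold are isotopic, so the surgeries can be performed on the two sides of a separating sphere. This gives smooth decompositions
$$M\#kS=A_0\#A_1,\qquad M'\#kS=A_0'\#A_1',$$
with $\pi_1A_i=\pi_1A'_i=\widehat G_i$, $\sigma(A_0)=-8$ and $\sigma(A'_0)=0$.

Suppose there is a homeomorphism $f$ between them. Since $b_2(P\#kS)=10+2k$, Proposition 5.2 shows that $f$ preserves the sides. By normal forms in free products, $\widehat G_0$ and $g\widehat G_1g^{-1}$ generate $\pi$ only if $g\in\widehat G_0\widehat G_1$. So, after an inner automorphism, $f_*$ preserves both subgroups.

Identify the two manifolds by $f$. The decompositions then define homotopic maps
$$M\#kS\to B\pi=B\widehat G_0\cup[0,1]\cup B\widehat G_1,$$
for which the preimages of $1/2$ are the two separating spheres.

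Make a homotopy between them topologically transverse to $1/2$ [FQ, §9.5]. The preimage is a compact oriented topological 4-manifold $Y$, possibly disconnected, bounded by the two spheres. It is spin, because $w_2(M\#kS)$ comes from $B\pi$ and $Y$ maps to a point. Cap it off to obtain a closed spin manifold $\widehat Y$.

The preimage of $B\widehat G_0\cup[0,1/2]$ is an oriented topological 5-manifold. Its boundary is obtained from $A_0$, $\pm A'_0$ and $\widehat Y$ by connected sums. Bordism invariance gives $\sigma(\widehat Y)=\pm8$ and $\operatorname{ks}(\widehat Y)=0$. This contradicts the formula $\operatorname{ks}=\sigma/8\pmod 2$ for closed spin topological 4-manifolds [FQ, §10.2]. ∎

## 8. Trisections: proof of Corollary 4

**Lemma 8.1.** *If $M$ and $M'$ are related by a $\pi_1$-preserving adjacency, then $M\#N\cong M'\#N'$ for some simply connected $N,N'$ with $b_2\le2$.*

*Proof.* Let $g$ be the genus of $\Sigma$. The pair $(\gamma,\gamma')$ is a Heegaard diagram of $\#^{g-1}S^1\times S^2$. So we can form a closed manifold from four 1-handlebodies arranged around $\Sigma$:
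$$Z=Z_{\alpha\beta}\cup Z_{\beta\gamma'}\cup Z_{\gamma'\gamma}\cup Z_{\gamma\alpha}.$$
It is obtained from $M$ by replacing the sector $Z_{\beta\gamma}$ with $U=Z_{\beta\gamma'}\cup Z_{\gamma'\gamma}$.

The trisection $(\Sigma;\beta,\gamma',\gamma)$ has a sector $\natural^{g-1}S^1\times D^3$. By [MSZ, Theorem 1.2], it is a connected sum of genus-one trisections. Hence $U$ is a boundary sum of the corresponding pieces.

In $g-1$ summands, $\gamma$ and $\gamma'$ are parallel, and the piece is $D^4$ or $S^1\times D^3$. The remaining piece is $D^4$, $D^2\times S^2$, or a punctured $\pm\mathbb{CP}^2$. By Laudenbach–Poénaru [LP], $Z$ is therefore $M$, $M\#\pm\mathbb{CP}^2$, or the result of surgery on one circle in $M$.

We have $\pi_1Z=\pi_1\Sigma/\langle\!\langle\alpha,\beta,\gamma,\gamma'\rangle\!\rangle$. By hypothesis the natural surjection $\pi_1M\to\pi_1Z$ is an isomorphism. In the last case the circle is thus null-homotopic, and the surgery is a connected sum with an $S^2$-bundle over $S^2$.

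So $Z\cong M\#N$ with $N$ as required. The symmetric argument gives $Z\cong M'\#N'$. ∎

Take $M_0,M_1$ from Theorem 1 with $k=2\ell$. A $\pi_1$-preserving chain of length at most $\ell$ would give $M_0\#N_0\cong M_1\#N_1$, with $N_i$ simply connected and $b_2(N_i)\le2\ell$. This is impossible.

On the other hand, $S^4$ is adjacent to $S^2\times S^2$ [I, §5]. Taking connected sums of diagrams gives a $\pi_1$-preserving adjacency from any $M$ to $M\#S$. Since $M_0$ and $M_1$ are stably diffeomorphic, some $\pi_1$-preserving chain joins them. ∎

## References

- [CS] D. Crowley, J. Sixt, *Stably diffeomorphic manifolds and $l_{2q+1}(\mathbb Z[\pi])$*, Forum Math. 23 (2011).
- [E] M. J. Evans, *Nielsen equivalence classes and stability graphs of finitely generated groups*, Ischia Group Theory 2006.
- [FQ] M. Freedman, F. Quinn, *Topology of 4-Manifolds*, Princeton, 1990.
- [G] R. Gompf, *Stable diffeomorphism of compact 4-manifolds*, Topology Appl. 18 (1984).
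- [HK1] I. Hambleton, M. Kreck, *Cancellation of hyperbolic forms and topological four-manifolds*, J. Reine Angew. Math. 443 (1993).
- [HK2] I. Hambleton, M. Kreck, *Cancellation, elliptic surfaces and algebraic structures on certain four-manifolds*, J. Reine Angew. Math. 444 (1993).
- [HN] T. Hofmann, J. Nicholson, *Second homotopy modules and infinite homotopy stable classes of four-manifolds*, arXiv:2611.31642.
- [I] G. Islambouli, *Comparing 4-manifolds in the pants complex via trisections*, arXiv:1707.07108.
- [Ka] S. Kang, *One stabilization is not enough for contractible 4-manifolds*, arXiv:2210.07510.
- [KNV] D. Kasprowski, J. Nicholson, S. Veselá, *Stable equivalence relations on 4-manifolds*, arXiv:2405.06637.
- [KPR] D. Kasprowski, M. Powell, A. Ray, *Counterexamples in 4-manifold topology*, EMS Surv. Math. Sci. 9 (2022).
- [KT] R. Kirby, L. Taylor, *Pin structures on low-dimensional manifolds*, LMS Lecture Note Ser. 151 (1990).
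- [K1] M. Kreck, *Some closed 4-manifolds with exotic differentiable structure*, Lecture Notes in Math. 1051 (1984).
- [K2] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).
- [KS] M. Kreck, J. Schafer, *Classification and stable classification of manifolds: some examples*, Comment. Math. Helv. 59 (1984).
- [LP] F. Laudenbach, V. Poénaru, *A note on 4-dimensional handlebodies*, Bull. Soc. Math. France 100 (1972).
- [Li] J. Lin, *Isotopy of the Dehn twist on $K3\#K3$ after a single stabilization*, Geom. Topol. 27 (2023).
- [Lu] M. Lustig, *Infinitely many pairwise homotopy inequivalent 2-complexes $K_i$ with fixed $\pi_1(K_i)$ and $\chi(K_i)$*, J. Pure Appl. Algebra 88 (1993).
- [MSZ] J. Meier, T. Schirmer, A. Zupan, *Classification of trisections and the generalized property R conjecture*, Proc. Amer. Math. Soc. 144 (2016).
- [N] J. Nicholson, *Stably free modules and the unstable classification of 2-complexes*, arXiv:2108.02220.
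- [R] M. Raynaud, *Modules projectifs universels*, Invent. Math. 6 (1968).
- [Sw] R. Swan, *Vector bundles and projective modules*, Trans. Amer. Math. Soc. 105 (1962).
- [T] P. Teichner, *On the star-construction for topological 4-manifolds*, Geometric Topology (Athens, GA, 1993), AMS/IP, 1997.
- [To] H. Toda, *Composition Methods in Homotopy Groups of Spheres*, Princeton, 1962.
- [W] C. T. C. Wall, *On simply-connected 4-manifolds*, J. London Math. Soc. 39 (1964).
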